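\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{pf}{\noindent{\bf Proof: }}{\hfill$\Box$\medskip}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cl}{cl}
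\DeclareMathOperator{\pr}{pr}

\title{The rank of the $p$-adic height pairing on abelian varieties with semistable ordinary reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\centerline{\bf Abstract}

On an abelian variety over $\Q$ of dimension $g$ and Mordell-Weil rank $r$ with semistable ordinary reduction at $p$, the $p$-adic Mazur-Tate height pairing has rank at least $(r-g)/2$. We prove this, and its analogues over number fields and for each eigencomponent under real multiplication.

\section*{Introduction}

The purpose of this paper is to prove an unconditional lower bound for the rank of the canonical $p$-adic height pairing. Let $A$ be an abelian variety of dimension $g$ over a number field $F$ of degree $d$, with semistable ordinary reduction at the places above $p$, and let $r$ be the rank of $A(F)$. We show in Theorem 4.1 that the cyclotomic Mazur-Tate pairing has rank at least
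\[\frac{r-dg}{2}.\]
There is no hypothesis on the endomorphisms of $A$, on $p$, or on the Tate-Shafarevich group.

The pairing was constructed in \cite{mata}, and Iovita and Werner \cite{iw} identified it with the pairing given by the unit root splitting. For good ordinary reduction it is also Schneider's pairing. Schneider \cite{sch} conjectured that his pairing is non-degenerate, and this is what makes the order of vanishing of the characteristic power series of the Selmer group equal to its corank.

Little is known about this conjecture. Bertrand \cite{be1} proved that the height of a point of infinite order on a CM elliptic curve over $\Q$ is non-zero, and Burungale and Disegni \cite{bd} proved generic non-vanishing in anticyclotomic families of CM abelian varieties. For ordinary newforms of analytic rank one, at least one of the two pairings attached to the two Frobenius eigenlines is non-zero \cite{bps}, \cite{aks}, but the argument does not say which. As is recalled in \cite{aks}, even the non-triviality of the canonical pairing is open in general for elliptic curves over $\Q$. For the related conjecture of Leopoldt, Waldschmidt \cite{wa1} proved, using a zero estimate of Masser \cite{ma}, that the $p$-adic rank of the units is at least half of the expected one. Our theorem is the counterpart of this result for heights. (The recently announced proof of the $p$-adic Schanuel conjecture, reported in \cite{bl}, concerns the multiplicative group. We do not use it.)

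Here are some consequences over $\Q$. The pairing is non-trivial as soon as $r>g$. On an elliptic curve it has rank at least $\lfloor r/2\rfloor$. The same holds for every eigencomponent of the pairing on the abelian variety of a newform with trivial character, with $r$ the rank over the Hecke field. If $\End(A_{\Qb})=\Z$, then orthogonal subgroups of ranks $r$ and $r'$ satisfy $rr'\le g^2$ (Theorem 4.2), which is an analogue of the six exponentials theorem.

These results fall short of Schneider's conjecture. In particular they say nothing about elliptic curves of rank one. That case lies exactly on the boundary of our inequality, as the four exponentials problem does for Waldschmidt's.

In section 1 we write the matrix of heights as a matrix of logarithms of algebraic points on a semiabelian variety $G$. Transcendence arguments become stronger when the functions involved have periods \cite{wa2}. Multiplicative reduction provides $p$-adic periods, as in Bertrand's work on Tate curves \cite{be2}, but good reduction provides none. The main idea of this paper, explained in section 2, is a substitute for them. We tensor $G$ with the ring of integers of a field containing the eigenvalues of Frobenius. In the reduction of the resulting variety, the abelian part contains an abelian subvariety $Y$ of half its dimension, in general not liftable, such that one component of the Mazur-Tate splitting extends from the formal group to all infinitesimal neighbourhoods of $Y$. As $Y$ is proper, few sections live on these neighbourhoods.

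In section 3 we combine this with the method of Gel'fond and Schneider in several variables \cite{wa2}, using derivatives to dispose of all other components. In section 4 the positivity of the N\'eron-Tate height takes care of the algebraic subgroups of $G$. The appendix contains the form of the zero estimate of Philippon \cite{ph} and Nakamaye \cite{na} that we need.

\section{$p$-adic heights and Mazur-Tate logarithms}

We fix embeddings of $\Qb$ into $\C$ and $\C_p$, and the branch of $\log$ with $\log p=0$. We call an abelian variety $X$ over $\Qb$ {\em ordinary} if it has semistable ordinary reduction over some finite extension of $\Q_p$. This property passes to products, duals and subquotients.

Let $X'$ be the dual of an ordinary $X$, and $P_X$ the Poincar\'e biextension. By \cite{mata}, 1.9, there is a unique map $\tau_X:P_X(\Qb_p)\to\Qb_p$ with the following properties. It is additive for both group laws, it satisfies $\tau_X(\lambda y)=\log\lambda+\tau_X(y)$, and over the formal groups it is the logarithm of the unique trivialization of the formal biextension. It is compatible with products and homomorphisms, see \cite{mata}, 1.10.

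Consider an extension
\[0\longrightarrow T\longrightarrow G\stackrel{\pi}{\longrightarrow}X\longrightarrow0\]
by a torus with character group $\Xi$. It is classified by a homomorphism $\cl:\Xi\to X'(\Qb)$, and each $\xi\in\Xi$ gives a map $\xi_*:G\to P_X|_{X\times\{\cl(\xi)\}}$. We define the {\em Mazur-Tate logarithm}
\[\ell_G:G(\Qb_p)\longrightarrow\Hom(\Xi,\Qb_p)=\Lie T\otimes\Qb_p,\qquad \ell_G(x)(\xi)=\tau_X(\xi_*x).\]
It is a homomorphism, it is functorial in $G$, and it restricts to $\log$ on $T$. A point of $G(\Qb_p)$ is {\em bounded} if it lies in a compact subgroup of $G(L)$ for some finite extension $L$ of $\Q_p$. Such a point has multiples arbitrarily close to zero.

Let $K$ be a number field of degree $n$ with ring of integers $O$ and an embedding $\omega:K\to\Qb$. If $K$ acts on a vector space $V$ over an extension of $\Qb$, then $V_\omega$ denotes the direct summand on which it acts through $\omega$.

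A {\em pair} $(G,\Lambda)$ consists of a semiabelian variety $G$ as above with an action of $O$, and a finitely generated $O$-module $\Lambda\subset G(\Qb)$ of bounded points. We attach to it the integers
\[l=\dim_K\Lambda\otimes\Q,\qquad c=\frac{\dim T}{n},\qquad h=\frac{2\dim X}{n},\qquad\varphi=\dim(\Lie X)_\omega\le h,\]
\[f=\varphi+c=\dim(\Lie G)_\omega,\qquad w=l+h+c .\]
Besides, $\nu$ denotes the dimension of the $\C_p$-span of the $\omega$-components of the vectors $\ell_G(x)$, $x\in\Lambda$. None of these numbers changes under an $O$-linear isogeny or on passing to a submodule of finite index in $\Lambda$.

A connected $O$-stable subgroup $H\subset G$ gives pairs $(H,\Lambda\cap H)$ and $(G/H,\mbox{image of }\Lambda)$, which we denote by $H$ and $G/H$. The numbers $l,c,h,\varphi$ are additive, and the functoriality of $\ell_G$ gives
\begin{equation}\label{super}
\nu(G)\ge\nu(H)+\nu(G/H).
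\end{equation}
For $G\ne0$ we put $\mu=f/w$. The pair is {\em balanced} if $\mu(G/H)\le\mu(G)$ for all such $H\ne G$.

We say that $K$ is {\em large} for $G$ if $n\ge3$ and if, over some finite extension of $\Q_p$, the characteristic polynomial of Frobenius on the abelian part of the semistable reduction of $X$ splits over $K$. This remains true over bigger local fields, and for subquotients of $G$.

Now let $F$ be a number field and $\Sigma$ a non-empty set of places above $p$. Put $d=\sum_{v\in\Sigma}[F_v:\Q_p]$. Let $\rho=(\rho_v)$ be a continuous $\Q_p$-valued idele class character which equals $\log\circ N_{F_v/\Q_p}$ on the units for $v\in\Sigma$ and is unramified outside $\Sigma$. The main example is the cyclotomic character, for which $d=[F:\Q]$. If $F$ is imaginary quadratic and $p$ splits, there is also an example with $d=1$.

Let $A$ be an abelian variety of dimension $g$ over $F$ with semistable ordinary reduction at the places in $\Sigma$. Its Mazur-Tate pairing is
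\[(\gamma',\gamma)=\sum_v\sigma_v(y),\qquad\gamma\in A(F),\ \gamma'\in A'(F),\]
where $y\in P_A(F)$ is any point above $(\gamma,\gamma')$ and $\sigma_v$ is the canonical $\rho_v$-splitting. Suppose that $y$ is an integral point of the biextension over the identity components of the N\'eron models. The canonical splitting of an unramified character vanishes on $y$, and splittings depend linearly on the character. Hence
\begin{equation}\label{height}
(\gamma',\gamma)=\sum_\iota\tau_{A^\iota}(\iota y),
\end{equation}
where $\iota$ runs over the $d$ embeddings $F\to\Qb$ which induce a place in $\Sigma$.

Let $E\subset\End_F(A)\otimes\Q$ be a totally real field, for instance $E=\Q$, and put
\[\delta=\frac{dg}{[E:\Q]}.\]
After an isogeny we may assume that $O_E$ acts on $A$, and hence by duality on $A'$. By functoriality the pairing decomposes over $\C_p$ into components indexed by the embeddings $\omega:E\to\Qb$.

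\begin{lemma}
Let $\Gamma\subset A(F)$ and $\Gamma'\subset A'(F)$ be torsion free $O_E$-submodules of ranks $r$ and $r'$, and fix $\omega:E\to\Qb$. There are an extension $K$ of $E$, an extension of $\omega$ to $K$, and a pair $(G,\Lambda)$ for which $K$ is large, such that
\[l=r,\qquad c=r',\qquad h=2\delta,\qquad\varphi=\delta,\]
and such that $\nu$ is the rank of the $\omega$-component of the pairing on $\Gamma'\times\Gamma$. If the N\'eron-Tate pairing between $\Gamma$ and $\Gamma'$ is non-degenerate, then so is the N\'eron-Tate pairing between $\pi(\Lambda)$ and $\cl(\Xi)$.
\end{lemma}

\begin{pf}
Passing to submodules of finite index, we may assume that $\Gamma$ and $\Gamma'$ are free over $O_E$ and lie in the identity components of the N\'eron models. Then $\Gamma'$ defines an extension $G_A$, over $O_F$, of the identity component of $A$ by the torus $T_A$ with character group $\Gamma'$. The ring $O_E$ acts on it. As the class group is finite, after shrinking $\Gamma$ we can lift it to an $O_E$-submodule of $G_A(O_F)$.

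Let $G_0$ be the push-out of $\prod_\iota G_A^\iota$ along the multiplication $T_A^d\to T_A$. It is an extension of $X_0=\prod_\iota A^\iota$ by $T_A$. Let $\Lambda_0$ be the image of the lift of $\Gamma$ under $x\mapsto(\iota x)_\iota$. Its points are bounded, and by (\ref{height}) we have $\ell_{G_0}(x)(\gamma')=(\gamma',\gamma)$ if $x\in\Lambda_0$ lies above $\gamma$. Since $E$ is totally real, $\dim(\Lie X_0)_\omega=\delta$.

Choose $K\supset E$ of degree at least $3$ containing the Frobenius eigenvalues of the abelian part of the reduction of $X_0$. Put $G=G_0\otimes_{O_E}O$ and $\Lambda=\Lambda_0\otimes_{O_E}O$. The $\omega$-components of the Lie algebra and of the logarithms are those for $G_0$, which gives the invariants. If we forget the action of $O$, then $(G,\Lambda)$ is isogenous to a power of $(G_0,\Lambda_0)$. The N\'eron-Tate pairing for $G_0$ is $d$ times that for $\Gamma$ and $\Gamma'$, so the last claim follows.
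\end{pf}

\section{Extending the Mazur-Tate splitting}

Let $(G,\Lambda)$ be a pair for which $K$ is large. We work over a finite extension $L$ of $\Q_p$ which is big enough for all objects to be defined and all tori to be split. Let $R$ be its ring of integers, $\varpi$ a uniformizer, $k$ the residue field, and $v$ the valuation with $v(\varpi)=1$. A hat denotes completion along the zero section of the special fibre, and dimensions of smooth $R$-schemes are relative dimensions. Pushing out along multiplication by an integer on $T$, we may assume that $\cl(\Xi)$ lies in the formal group of $X'$.

Let $u:\tilde X^{an}\to X^{an}$ be Raynaud's uniformization, see \cite{bolu}. Here $\tilde X$ is an extension
\[0\longrightarrow T_0\longrightarrow\tilde X\stackrel{q}{\longrightarrow}B\longrightarrow0\]
of an abelian variety $B$ by a torus, and $B$ extends to an ordinary abelian scheme $\cB$ over $R$. The points $\cl(\xi)$ lift to the formal group of $\tilde X'$ and project to that of $\cB'$. They define an extension $\cE$ of $\cB$ by $T$, with an action of $O$ and with special fibre $\cB_k\times T_k$.

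The Poincar\'e biextensions of $X$ and $B$ have isomorphic pull-backs to $\tilde X\times\tilde X'$ by \cite{we}, 3.1. Therefore
\begin{equation}\label{unif}
\tilde X\times_XG\simeq\tilde X\times_B\cE
\end{equation}
as rigid analytic extensions of $\tilde X$ by $T$. In particular we get a projection $\pr:\hat G\to\hat\cE$.

The formal trivialization of the Poincar\'e biextension of $\cB$ gives a retraction $\chi:\hat\cE\to\hat T$ which lifts the projection of the special fibre. It is $O$-linear by the rigidity of formal tori. By \cite{iw}, section 3 (see also \cite{we}, 7.1), we have
\[\ell_G=\log\circ\,\chi\circ\pr\qquad\mbox{on }\hat G.\]

Let $\fp$ be the prime of $K$ induced by $\omega$, and put $n_\fp=[K_\fp:\Q_p]$. The action of $O\otimes\Z_p$ gives a decomposition $\hat T=\hat T_\fp\times\hat T^\fp$ with $\dim\hat T_\fp=n_\fp c$. We write $t_\fp$ for the first component of $t\in\hat T$.

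\begin{lemma}
There is an $O$-stable abelian subvariety $Y\subset\cB_k$ such that $Y[\fp^\infty]$ is connected and $2\dim Y+\dim T_0=n\varphi$.
\end{lemma}

\begin{pf}
The Frobenius endomorphism of $\cB_k$ is semisimple and commutes with $O$, and its characteristic polynomial splits over $K$. Hence $\cB_k$ is the sum, with finite intersections, of $O$-stable abelian subvarieties $B_\lambda$ on which Frobenius acts as an element $\lambda\in O$. The group $B_\lambda[\fp^\infty]$ is connected if $\lambda\in\fp$ and \'etale otherwise. Put $Y=\sum_{\lambda\in\fp}B_\lambda$.

Then $Y[\fp^\infty]$ has height $2n_\fp\dim Y/n$ and is isogenous to the connected part of $\cB_k[\fp^\infty]$. The latter is the special fibre of the formal torus $\hat\cB_\fp$, whose character group is free over $O_\fp$ of rank $\dim(\Lie B)_\omega$. Thus $2\dim Y=n\dim(\Lie B)_\omega$. Since $\dim T_0=n\dim(\Lie T_0)_\omega$, the claim follows.
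\end{pf}

We regard $Y$ as the closed subscheme $Y\times\{1\}$ of $\cE$. Let $\cI$ be its ideal, which contains $\varpi$. For $M\ge2$ let $\cN_M\subset\cE$ be the subscheme defined by $\cI^M$. Put
\[b=1+\dim\cE-\dim Y-n_\fp c .\]

\begin{proposition}
There is a closed subscheme $Z_M\subset\cN_M$ with the following properties.

i) If $z\in\hat\cE(O_{\C_p})$ is congruent to zero modulo $\varpi$ and $\chi(z)_\fp=1$, then the reduction of $z$ modulo $\varpi^M$ is a point of $Z_M$.

ii) For every line bundle $\mathcal U$ on $\cB$, the $R$-module $H^0(Z_M,\mathcal U)$ has length at most $M^b\,h^0(Y,\mathcal U)$.
\end{proposition}

\begin{pf}
We will extend $\chi_\fp$ to $\cN_M$. Choose a generator $\alpha\in O$ of a power of $\fp$ which is divisible by $p^M$ in $O_\fp$. On a scheme with an ideal $J\ni p$ such that $J^M=0$, the points of $\hat T_\fp$ congruent to $1$ modulo $J$ are killed by $p^M$, and hence by $\alpha$.

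Let $C$ be the kernel of $\alpha$ on $\ker\chi\simeq\hat\cB$. It is a finite flat subgroup of $\cE$ which maps isomorphically onto the connected part $\cB[\alpha]^0$, and its special fibre lies in $\cB_k\times\{1\}$. So $\cE_1=\cE/C$ is an extension of $\cB_1=\cB/\cB[\alpha]^0$ by $T$, with split special fibre. Multiplication by $\alpha$ on $\cE$ factors through a homomorphism
\[\psi:\cE_1\longrightarrow\cE.\]
It restricts to $\alpha$ on $T$ and induces an \'etale isogeny $\cB_1\to\cB$. The retraction $\chi$ descends to $\chi_1:\hat\cE_1\to\hat T$, and $\chi\circ\psi=\alpha\circ\chi_1$.

Since $Y[\alpha]$ is connected, the image $Y_1$ of $Y$ in $\cB_1$ is $Y/Y[\alpha]$, and it maps isomorphically onto $Y$. By \'etaleness the inverse isomorphism $Y\to Y_1$ extends uniquely to the $M$-th infinitesimal neighbourhood of $Y$ in $\cB$. Locally on this neighbourhood we can lift the resulting map to a map $z_1$ with values in $\cE_1$ which sends $Y$ into $Y_1\times\{1\}$. The tautological point $z$ of $\cE(\cN_M)$ is then locally of the form
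\[z=\psi(z_1)\,t,\qquad t\in\hat T,\quad t\equiv1\bmod\cI .\]
Another choice of $z_1$ changes $t$ by the image under $\alpha$ of a point of $\hat T$ congruent to $1$ modulo $\cI$. So $t_\fp$ is a well-defined morphism $\cN_M\to\hat T_\fp$. We let $Z_M$ be its fibre over $1$.

For a point as in i), reduced modulo $\varpi^M$, we find $\chi(z)=\alpha(\chi_1(z_1))\,t$. Hence $t_\fp=\chi(z)_\fp=1$, which proves i).

In the local coordinate $t$, the scheme $Z_M$ is the $M$-th neighbourhood of $Y$ in $\cB\times\hat T^\fp$. So if $\cJ$ is the ideal of $Y$ in $Z_M$, then $\cJ/\cJ^2$ is a vector bundle of rank $b$, and $\cJ^i/\cJ^{i+1}=\Sym^i(\cJ/\cJ^2)$ for $i<M$. The bundle $\cJ/\cJ^2$ is a successive extension of three trivial bundles. They are the line generated by $\varpi$, the conormal bundle of $Y$ in $\cB_k$, and the cotangent space of $\hat T^\fp$. Hence $\cO_{Z_M}$ has a filtration with $\binom{M-1+b}{b}\le M^b$ steps, all isomorphic to $\cO_Y$. This gives ii).
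\end{pf}

\section{A rank estimate for Mazur-Tate logarithms}

We keep the pair $(G,\Lambda)$ and the notation of section 2. We put $\kappa=\dim G$ and let $W\subset\Lie G$ be the sum of the eigenspaces for the embeddings of $K$ other than $\omega$.

Fix a very ample symmetric line bundle $\cL$ on $X$, rigidified at zero, and a basis of $H^0(X,\cL)$. Choose a homomorphism $a:\Xi\to X(\Qb)$ whose composite with the polarization of $\cL$ is $\cl$. After a further push-out, $a(\Xi)$ lies in the formal group at $p$. We identify $\Xi$ with $\Z^{nc}$.

Let $F_0$ be a number field over which all these data, $\Lambda$ and a basis $\partial_1,\partial_2,\ldots$ of $W$ are defined. We may assume $F_0\subset L$, and we call the induced place $v_0$. Let $S$ be a finite set of places of $F_0$, containing those above $p$ and $\infty$, such that the ring of $S$-integers is principal and all the data are integral with good reduction outside $S$. At every place we give $\cL$ its canonical metric $\|\;\|_v$.

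The degree of the metrized line $\cL_{a(\xi)}$ is a N\'eron-Tate height, so it is $O(|\xi|^2)$. By Dirichlet's theorem on $S$-units, this line has a generator $e_\xi$ with
\[\|e_\xi\|_v=1\quad(v\notin S),\qquad\log\|e_\xi\|_v=O(1+|\xi|^2)\quad(v\in S).\]
For $x\in G$ we view $\xi_*x$ as a non-zero element of $\cL_{\pi x+a(\xi)}\otimes\cL_{\pi x}^{-1}\otimes\cL_{a(\xi)}^{-1}$. The function $\log\|\xi_*x\|_v$ is additive in $\xi$, and additive and continuous in $x$. For $s\in H^0(X,\cL)$ the formula
\[s_\xi(x)=\frac{s(\pi x+a(\xi))}{\xi_*x\otimes e_\xi}\]
defines a section of $\pi^*\cL$ on $G$. It has weight $\xi$, in the sense that $s_\xi(tx)=\xi(t)^{-1}s_\xi(x)$ for $t\in T$.

Fix a real number $\theta>2$. For a large integer $N$ put
\[Q=\lfloor N^\theta\rfloor,\qquad m=\lfloor Q/N^2\rfloor,\qquad M=\lfloor Q(\log Q)^2\rfloor .\]
In this section $C$, $C_0$ and $\epsilon$ denote positive constants independent of $N$. A {\em monomial} is a product of $m$ sections $s_\xi$, with $s$ in the chosen basis and $\xi\in[0,N]^{nc}$.

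\begin{lemma}
There are at least $C^{-1}Q^\kappa N^{-n(h+c)}$ linearly independent monomials, and at most $CQ^\kappa$.
\end{lemma}

\begin{pf}
Every $\xi\in[0,mN]^{nc}$ is a sum of $m$ vectors whose coordinates are obtained by rounding those of $\xi/m$ up or down. One of these vectors occurs at least $m/2^{nc}$ times. As $\cL$ is very ample, the monomials of weight $\xi$ therefore span a space of dimension at least $C^{-1}m^{\dim X}$. This space has dimension at most $h^0(X,\cL^m)$. Now sum over $\xi$.
\end{pf}

Let $U\subset(\Lie T)_\omega\otimes L$ be the $\nu$-dimensional space spanned by the $\ell_G(x)_\omega$, $x\in\Lambda$. Let $U_1\subset\Lie\hat T_\fp\otimes L$ be the space of vectors whose $\omega$-component lies in $U$. It has dimension
\[j=(n_\fp-1)c+\nu .\]
Choose a basis $y_1,\ldots,y_j$ of $U_1$ in $p^2\Lie T(R)$. For a fixed large integer $e$ put
\[\cD=\{x\in\hat G(O_{\C_p}):\ x\equiv0\bmod p^e,\ \ \ell_G(x)_\omega\in U\otimes\C_p\}.\]
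Every $x\in\cD$ can be written as
\begin{equation}\label{dec}
x=z\cdot\exp(\zeta_1y_1+\cdots+\zeta_jy_j),\qquad|\zeta_i|\le1,
\end{equation}
where $\pr(z)$ satisfies the conditions of Proposition 2.2 i). Indeed, we can take $\chi(\pr x)_\fp$ as the second factor.

Replacing $\Lambda$ by a multiple, we may assume that it is torsion free and contained in $\cD$. As $\ell_G$ is $O$-linear, $\cD$ also contains the exponential of a fixed ball in $W\otimes\C_p$.

\begin{lemma}
Suppose that $(c-\nu)\theta>n(h+c-\varphi)$. For large $N$ there is a non-zero combination $\Phi$ of linearly independent monomials, with integer coefficients of absolute value at most $\exp(Q)$, such that
\[\|\Phi(x)\|_{v_0}\le\exp(-M/C)\qquad\mbox{for all }x\in\cD.\]
\end{lemma}

\begin{pf}
Enlarging $L$, we have $u^*\cL\simeq q^*\cM$ for an ample line bundle $\cM$ on $\cB$. A section $s$ of $\cL$ has a Fourier expansion $\sum_\eta s^\eta$ indexed by the characters of $T_0$. Here $s^\eta$ is a section of $\cM\otimes\cO_\eta$ on $B$, with $\cO_\eta$ algebraically equivalent to zero. The transformation law of theta functions gives
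\[v(s^\eta)\ge\epsilon|\eta|^2-C,\]
where valuations of sections refer to the model over $R$; see \cite{bolu}, sections 5 and 6, or \cite{fc}, II.5.

Translation by the integral point $a(\xi)$ preserves the valuations of the Fourier coefficients, and under (\ref{unif}) the map $\xi_*$ is an integral trivialization on $\cE$. Hence, for $\xi\in[0,N]^{nc}$, the Fourier coefficients of $s_\xi$ are sections of $\cM\otimes\cO_\eta$ on $\cE_L$ of valuation at least $\epsilon|\eta|^2-CN^2$. Since $|\eta_1+\cdots+\eta_m|^2\le m\sum|\eta_i|^2$, an integral combination $\Phi$ of monomials has coefficients $\Phi^\eta$ with
\[v(\Phi^\eta)\ge\epsilon|\eta|^2/m-CQ.\]

We now substitute (\ref{dec}). The part of weight $\xi$ is multiplied by $\exp(-\sum\zeta_i\xi(y_i))$, a power series in which $\zeta^{\bf i}$ has a coefficient of valuation at least $|{\bf i}|$. Thus
\[\Phi(x)=\sum_{\eta,{\bf i}}\Phi^{\eta,{\bf i}}(z)\,\zeta^{\bf i},\qquad v(\Phi^{\eta,{\bf i}})\ge\epsilon|\eta|^2/m+|{\bf i}|-C_0Q .\]
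Here $C_0$ is an integer, and $\Phi^{\eta,{\bf i}}$ is a section of $\cM^m\otimes\cO_\eta$ on $\cE_L$ which depends additively on $\Phi$.

The integral section $\varpi^{C_0Q}\Phi^{\eta,{\bf i}}$ is divisible by $\varpi^M$, except for at most $C(mM)^{\dim T_0/2}M^j$ indices $(\eta,{\bf i})$. For each of these we require that it vanish on $Z_M$. By Proposition 2.2 i), every term of the sum then has valuation at least $M-C_0Q$ on $\cD$. The canonical metric differs from the model metric of $\cM$ by a bounded factor on the formal group, so this gives the required bound.

It remains to count. We have $h^0(Y,\cM^m\otimes\cO_\eta)\le Cm^{\dim Y}$. By Proposition 2.2 ii) and Lemma 2.1, our conditions say that $\Phi$ lies in the kernel of a homomorphism to a finite group whose order has logarithm at most
\[Cm^{\dim T_0/2+\dim Y}M^{\dim T_0/2+j+b}=Cm^{n\varphi/2}M^{\kappa-n\varphi/2-c+\nu+1}.\]
This is at most $(\log Q)^CQ^{\kappa-c+\nu+1}N^{-n\varphi}$. By Lemma 3.1, the number of combinations of a maximal independent set of monomials with coefficients in $[0,\exp Q]$ has logarithm at least $C^{-1}Q^{\kappa+1}N^{-n(h+c)}$. By our hypothesis on $\theta$ the second number is the larger one for large $N$. So two combinations have the same image, and we take their difference.
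\end{pf}

Fix a $\Z$-basis of $\Lambda$. Let $\Omega$ be the set of points with coordinates in $[0,N]$, and let $\Omega(i)$ be the set of sums of $i$ elements of $\Omega$.

\begin{lemma}
For large $N$, the section $\Phi$ of Lemma 3.2 vanishes to order greater than $\kappa Q$ along $W$ at every point of $\Omega(\kappa)$.
\end{lemma}

\begin{pf}
Otherwise there are a point $x\in\Omega(\kappa)$ and a derivative $\partial^{\bf i}$ of minimal order $|{\bf i}|\le\kappa Q$ which does not vanish at $x$. By minimality $\beta=\partial^{\bf i}\Phi(x)$ is a well-defined non-zero element of $\cL^m_{\pi x}$, rational over $F_0$. It can be computed in any local trivialization.

For $v\notin S$ everything is integral, so $\|\beta\|_v\le1$.

Let $v\in S$. As $X(F_{0,v})$ is compact, there is a ball in $\Lie G$, independent of $x$, such that $\pi^*\cL$ has an analytic trivialization on the translate by $x$ of its exponential, with norm between $C^{-1}$ and $C$. On this set $|\log\|\xi_*(\cdot)\|_v|\le CN^2$ for $\xi\in[0,N]^{nc}$, and therefore $\|\Phi\|_v\le\exp(CQ)$. Cauchy's inequality gives $\|\beta\|_v\le\exp(CQ\log Q)$.

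At $v_0$ we apply Cauchy's inequality on a ball in $W\otimes\C_p$ instead. Lemma 3.2 gives $\|\beta\|_{v_0}\le\exp(-M/C+CQ)$.

By the product formula, the normalized sum of the $\log\|\beta\|_v$ is $-m$ times the N\'eron-Tate height of $\pi x$, so it is at least $-CQ$. This contradicts the three upper bounds, as $M/(Q\log Q)\to\infty$.
\end{pf}

For $X=0$ the next statement is the $p$-adic theorem of Waldschmidt and Masser on matrices of logarithms.

\begin{theorem}
Let $(G,\Lambda)$ be a balanced pair for which $K$ is large. Then
\[\varphi+\nu\ \ge\ \frac{(\varphi+c)(\varphi+l)}{l+h+c}.\]
\end{theorem}

\begin{pf}
If the inequality fails, then $(c-\nu)w>f(h+c-\varphi)\ge0$. In particular $f\ge c>\nu$. Since $nw/f\ge n\ge3$, we can choose $\theta>2$ with
\[\frac{n(h+c-\varphi)}{c-\nu}<\theta<\frac{nw}{f}.\]
By Lemmas 3.2 and 3.3 we may apply Proposition 5.1 with $D=mN$. We obtain a connected subgroup $H\ne G$, which is defined over $\Qb$ like every connected subgroup of $G$.

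Let $a_1$ and $c_1$ be the dimensions of the abelian and toric parts of $G/H$. Let $l_1$ be the $\Z$-rank of the image of $\Lambda$ in $G/H$, and $f_1$ the codimension of $W+\Lie H$ in $\Lie G$. The image of $\Omega$ has at least $N^{l_1}$ elements, and the image of $W$ has dimension $a_1+c_1-f_1$. So Proposition 5.1 gives
\[Q^{a_1+c_1-f_1}N^{l_1}\le Cm^{a_1}(mN)^{c_1},\qquad\mbox{hence}\qquad N^{l_1+2a_1+c_1}\le CN^{\theta f_1}.\]
The exponents take only finitely many values, so for large $N$ we have
\[0<l_1+2a_1+c_1\le\theta f_1 .\]

Let $H'$ be the smallest $O$-stable subgroup containing $H$. The $\omega$-component of $\Lie H'$ is the projection of $\Lie H$ to $(\Lie G)_\omega$. Hence $f(G/H')=f_1>0$, and $H'\ne G$. As $G/H'$ is a quotient of $G/H$, we also have $n\,w(G/H')\le l_1+2a_1+c_1$. Therefore $\mu(G/H')\ge n/\theta>\mu(G)$, and the pair is not balanced.
\end{pf}

\section{The height pairing has rank at least $(r-g)/2$}

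We return to the abelian variety $A$ over $F$, the character $\rho$, the totally real field $E$ and the number $\delta=dg/[E:\Q]$ of section 1.

\begin{theorem}
Suppose that $A$ has semistable ordinary reduction at the places in $\Sigma$, and let $r=\dim_EA(F)\otimes\Q$. Then for every embedding $\omega$ of $E$, the $\omega$-component of the Mazur-Tate pairing has rank at least $(r-\delta)/2$.

In particular, the cyclotomic pairing on $A'(F)\times A(F)$ has rank at least $\frac12(\operatorname{rank}A(F)-[F:\Q]\,g)$.
\end{theorem}

\begin{pf}
Let $(G,\Lambda)$ be the pair attached by Lemma 1.1 to submodules of finite index in $A(F)$ and $A'(F)$. Then $l=c=r$, $f=\delta+r$ and $w=2(\delta+r)$.

We first show that
\begin{equation}\label{pos}
l(G/H)\ge c(G/H)
\end{equation}
for every connected $O$-stable subgroup $H$. The characters of the toric part of $G/H$ form a subgroup $\Xi_H\subset\Xi$ of rank $n\,c(G/H)$. Their extension classes come from the dual of $X/\pi(H)$. So they are orthogonal to $\pi(\Lambda\cap H)$ for the N\'eron-Tate pairing. This pairing is non-degenerate between $\pi(\Lambda)$ and $\cl(\Xi)$, which both have rank $nr$. Hence $c(G/H)+l(H)\le r$, which is (\ref{pos}).

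Choose $H_1\ne G$ with $\mu(G/H_1)$ maximal, then $H_2\subsetneq H_1$ with $\mu(H_1/H_2)$ maximal, and so on. We get a filtration $G=H_0\supset H_1\supset\cdots\supset H_s=0$ with balanced quotients $G_i=H_{i-1}/H_i$. We mark their invariants by the index $i$. By maximality $\mu_1\ge\cdots\ge\mu_s$, and we put $\mu_{s+1}=0$. From (\ref{super}) and Theorem 3.4 we obtain
\[\delta+\nu\ \ge\ \sum_i\frac{f_i(\varphi_i+l_i)}{w_i}\ =\ \sum_i\frac{f_i^2}{w_i}+\sum_i\mu_i(l_i-c_i).\]
By the Cauchy-Schwarz inequality the first sum on the right is at least $f^2/w=(\delta+r)/2$. The second one equals
\[\sum_i(\mu_i-\mu_{i+1})\big(l(G/H_i)-c(G/H_i)\big),\]
which is non-negative by (\ref{pos}). Hence $\nu\ge(r-\delta)/2$. The last assertion is the case $E=\Q$.
\end{pf}

If $A$ has no further endomorphisms, we can also treat two unrelated subgroups.

\begin{theorem}
Suppose in addition that $d=1$ and $\End(A_{\Qb})\otimes\Q=E$. Let $\Gamma\subset A(F)$ and $\Gamma'\subset A'(F)$ be $O_E$-submodules of ranks $r$ and $r'$. Then the rank $\nu$ of each component of the Mazur-Tate pairing on $\Gamma'\times\Gamma$ satisfies
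\[(r-\nu)(r'-\nu)\le(\delta+\nu)^2 .\]
\end{theorem}

\begin{pf}
We may assume that $\Gamma$ and $\Gamma'$ are torsion free. Consider the pair of Lemma 1.1. Here $X=A\otimes_{O_E}O$, and its abelian subvarieties correspond to the $E$-subspaces of $K$. So a connected $O$-stable subgroup $H$ has $\pi(H)=X$ or $\pi(H)=0$.

In the first case the classes $\cl(\xi)$ with $\xi\in\Xi_H$ are zero. As $\cl$ is injective, this forces $H=G$. In the second case $\Lambda\cap H$ is finite, so
\[\mu(G/H)=\frac{\delta+c_1}{r+2\delta+c_1}\qquad\mbox{for some }c_1\le r'.\]
This expression increases with $c_1$. Hence the pair is balanced, and Theorem 3.4 gives $(\delta+\nu)(r+r'+2\delta)\ge(\delta+r)(\delta+r')$. This is equivalent to the claim.
\end{pf}

\begin{corollary}
Let $A$ be an abelian variety of dimension $g$ over $\Q$ with semistable ordinary reduction at $p$, and consider its cyclotomic Mazur-Tate pairing.

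i) If the rank of $A(\Q)$ exceeds $g$, then the pairing is not identically zero.

ii) Suppose that $A$ is an elliptic curve, or the abelian variety of a newform of weight two and trivial character. Let $r$ be the rank of $A(\Q)$ over the Hecke field. Then every component of the pairing has rank at least $\lfloor r/2\rfloor$.

iii) If $\End(A_{\Qb})=\Z$, then orthogonal subgroups of ranks $r$ and $r'$ satisfy $rr'\le g^2$. In particular, if the rank of $A(\Q)$ exceeds $g^2$, then no point of infinite order lies in the kernel of the pairing.
\end{corollary}

\begin{pf}
Parts i) and ii) are Theorem 4.1 with $\delta=g$ and $\delta=1$, respectively. Part iii) is Theorem 4.2 with $\nu=0$.
\end{pf}

At primes of good ordinary reduction all these statements apply to Schneider's pairing, by \cite{mata}, 1.11.6.

\section{Appendix}

We need a zero estimate whose constant does not depend on the two degrees involved, because the degree along the torus is much larger than the degree on the abelian quotient. The argument is that of \cite{ph} and \cite{na}.

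Let $G$ be an extension of an abelian variety $X$ over $\C$ by the torus $T$, let $\kappa=\dim G$, and let $\cL$ be very ample on $X$. Choose a basis of $\Xi$ and compactify each factor of $T$ to a projective line. This gives a fibration $\pi:\overline G\to X$ on which $G$ acts. Its boundary divisor $G_\infty$ is nef and relatively ample, and $G_\infty^{\dim T+1}$ is numerically trivial. For $m,D\ge1$ the line bundle
\[\cH=\pi^*\cL^m\otimes\cO(DG_\infty)\]
is ample. Its sections are the sums of sections of $\pi^*\cL^m$ on $G$ whose weights have coordinates in $[-D,D]$.

\begin{proposition}
Let $W\subset\Lie G$ be a subspace, $\Omega\subset G(\C)$ a finite set containing $0$, and $Q\geq 0$ an integer. Suppose that a non-zero section $\Phi$ of $\cH$ vanishes to order greater than $\kappa Q$ along $W$ on $\Omega(\kappa)$. Then there is a connected subgroup $H\ne G$ such that
\[\binom{Q+s}{s}\cdot\#\big((\Omega+H)/H\big)\le Cm^{a_1}D^{c_1}.\]
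Here $s=\dim W/(W\cap\Lie H)$, the numbers $a_1$ and $c_1$ are the dimensions of the abelian and toric parts of $G/H$, and $C$ depends only on $\overline G$ and $\cL$.
\end{proposition}

\begin{pf}
For $0\le i\le\kappa$ let $\cI_i$ be the ideal on $G$ generated by the derivatives of order at most $iQ$ along $W$ of the translates of $\Phi$ by $\Omega(i)$. Their zero sets decrease, contain $0$, and have dimension less than $\kappa$. So for some $i<\kappa$ the zero sets of $\cI_i$ and $\cI_{i+1}$ have the same dimension. Let $V$ be a component of the latter of this dimension, and let $H$ be the identity component of its stabilizer.

Let $\cJ$ be the sum of the translates of $\cI_i$ by the points of $V$. A point $x$ is a zero of $\cJ$ if and only if $x+V$ is a component of the zero set of $\cI_i$. Hence the zero set of $\cJ$ is a finite union of cosets of $H$. The derivatives of order at most $Q$ along $W$ of the sections of $\cJ$ vanish on $\Omega+H$. Therefore $\cO_G/\cJ$ has length at least $\binom{Q+s}{s}$ along each coset in $\Omega+H$.

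We claim that $\cJ$ is generated by global sections of $\cH^2$. Let $\alpha:G\times\overline G\to\overline G$ be the action, and consider $p_2^*\cH^2\otimes\alpha^*\cH^{-1}$. On each fibre $\{x\}\times\overline G$ it is the twist of $\cH$ by an element of $\mathrm{Pic}^0(X)$. Such a twist is globally generated and has no higher cohomology. So for given $x,y\in G$ our bundle has a section $\Psi$ over a neighbourhood of this fibre which does not vanish at $(x,y)$. The Taylor coefficients of $\Psi\cdot\alpha^*\Phi$ at $x$, of order at most $iQ$ along $W$, are global sections of $\cH^2$. By Leibniz's rule they generate, near $y$, the same ideal as the corresponding derivatives of the translate of $\Phi$ by $x$. This proves the claim.

Now intersect $\kappa-\dim H$ general sections of $\cH^2$ lying in $\cJ$. They meet properly in $G$. Translations preserve the numerical class of $\cH$, so B\'ezout's theorem gives
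\[\binom{Q+s}{s}\cdot\#\big((\Omega+H)/H\big)\cdot(\cH^{\dim H}\cdot\overline H)\le2^\kappa(\cH^\kappa).\]
The right hand side is a constant multiple of $m^{\dim X}D^{\dim T}$. In the expansion of $(\cH^{\dim H}\cdot\overline H)$ all terms are non-negative, and the term of degree $\dim\pi(H)$ in $\pi^*\cL$ is at least $m^{\dim X-a_1}D^{\dim T-c_1}$. The proposition follows.
\end{pf}

\end{document}
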